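\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\En}{\mathcal E}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Laakso graphs and uniform convexity]{The Laakso graphs detect the power type of uniform convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Banach space has an equivalent $2$-uniformly convex norm if and only if the $n$th Laakso graph requires distortion at least a constant multiple of $\sqrt n$ in it. For every infinite dimensional space, the growth of this distortion determines the infimal power type of uniform convexity. This answers a question of Baudier and Gartland on fork $p$-convexity, with no loss in the exponent for $p=2$ and an arbitrarily small loss for $p>2$.
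\end{abstract}

\maketitle

\section{Introduction}

For $p\in[2,\infty)$, a real Banach space $X$ is called $p$-convex if it has an equivalent norm whose modulus of convexity is at least a positive multiple of $\e^p$. Let $q(X)$ be the infimum of such $p$. By~\cite{Enf72,Pis75}, it is finite exactly when $X$ is superreflexive.

Lee, Naor and Peres~\cite{LNP09} and Mendel and Naor~\cite{MN13} characterized $p$-convexity metrically by Markov $p$-convexity, an inequality between averages along arbitrary Markov chains. Baudier and Gartland~\cite{BG24} introduced a deterministic relaxation of it, called fork $p$-convexity. We only need its form for Lipschitz mappings: there is $\Pi<\infty$ such that every $X$-valued mapping $f$ on a binary tree $\{-1,1\}^{\le 2^k}$ satisfies
\begin{equation}\label{eq:fork}
\sum_{s=1}^{k-1}\frac{1}{2^{k-1-s}}\sum_{t=1}^{2^{k-1-s}}
\min_{\omega,\eta,\eta'}\frac{\|f(\omega,1,\eta)-f(\omega,-1,\eta')\|^p}{2^{sp}}
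\le \Pi^p\,\mathrm{Lip}(f)^p,
\end{equation}
where $\omega$ has length $(2t-1)2^s$ and $\eta,\eta'$ have length $2^s-1$. They asked~\cite[Problem~3]{BG24} whether a fork $p$-convex Banach space is $q$-convex for $q=p$, or at least for all $q>p$.

\begin{theorem}\label{thm:fork}
Every fork $2$-convex Banach space is $2$-convex. For $p\in(2,\infty)$, every fork $p$-convex Banach space is $q$-convex for all $q>p$.
\end{theorem}

We do not know whether one can take $q=p$ when $p>2$.

Theorem~\ref{thm:fork} follows from a stronger result about a single sequence of graphs. Let $L_0$ be a directed edge. The Laakso graph $L_{n+1}$ (see~\cite{Laa02,LP01}) is obtained from $L_n$ by replacing each edge $a\to b$ with the six edges
\begin{equation}\label{eq:rule}
a\to a',\qquad a'\to c_\pm,\qquad c_\pm\to b',\qquad b'\to b,
\end{equation}
where $a',b',c_+,c_-$ are new vertices. We give $L_n$ its undirected shortest path metric $\rho$, and write $c_X(L_n)$ for the infimal bi-Lipschitz distortion of an embedding of $L_n$ into $X$.

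Following Bourgain's characterization of superreflexivity by binary trees~\cite{Bou86}, Johnson and Schechtman~\cite{JS09} proved that $X$ is superreflexive if and only if $c_X(L_n)$ is unbounded. Quantitatively, by~\cite[Thm.~1.6]{MN13},
\begin{equation}\label{eq:known}
X\text{ is $p$-convex}\implies \inf_{n\in\N}\frac{c_X(L_n)}{n^{1/p}}>0.
\end{equation}
Our main theorem reverses this implication.

\begin{theorem}\label{thm:laakso}
Let $X$ be a Banach space.
\begin{enumerate}
\item[(i)] If $X$ is not $2$-convex, then $c_X(L_n)=o(\sqrt n)$.
\item[(ii)] If $X$ is infinite dimensional and superreflexive, then
$$c_X(L_n)=n^{1/q(X)+o(1)}.$$
\end{enumerate}
\end{theorem}

Throughout, $A\lesssim B$ means that $A$ is at most a universal constant times $B$. A subscript lists parameters on which the constant may depend. Direct sums of normed spaces carry the maximum norm.

To deduce Theorem~\ref{thm:fork}, let a word of length at most $4^n$ describe a directed walk in $L_n$ from the initial vertex, one edge per letter. At a vertex $a'$ the letter $\pm1$ selects the side leading to $c_\pm$. At other vertices it is ignored. Suppose that $s\in\{2,4,\ldots,2n-2\}$ and $t$ is odd. After $(2t-1)2^s$ steps the walk is at a vertex $a'$, and after $2^s$ more steps it is at the corresponding $c_+$ or $c_-$, according to the first of these steps. Moreover $\rho(c_+,c_-)=2^{s+1}$. Compose this mapping with an embedding of $L_n$ and apply~\eqref{eq:fork} with $k=2n$. We get
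$$
2^{p-1}(n-1)\le \Pi^p c_X(L_n)^p.
$$
Thus $X$ is superreflexive by~\cite{JS09}, and Theorem~\ref{thm:laakso} gives both assertions.

\begin{remark}
If $X$ and $X^*$ are both $2$-convex, then $X$ has cotype $2$ and type $2$. By Kwapie\'n's theorem~\cite{Kwa72} and Theorem~\ref{thm:laakso}(i), it follows that $X$ is isomorphic to a Hilbert space if and only if neither $c_X(L_n)$ nor $c_{X^*}(L_n)$ is $o(\sqrt n)$.
\end{remark}

\subsection{Dyadic trees}
A dyadic tree of height $n$ in $X$ is a family of vectors $x_\alpha$, indexed by $\alpha\in\{-1,1\}^{\le n}$, such that
$$
x_{\alpha,\pm1}=x_\alpha\pm d_\alpha\qquad(|\alpha|<n)
$$
for some vectors $d_\alpha$, called its increments. Along a uniformly random branch it is a martingale, which we call a dyadic martingale. Let $\theta_n(X)$ be the supremum of $\min_\alpha\|d_\alpha\|$ over the dyadic trees of height $n$ in the unit ball of $X$. James~\cite{Jam72} proved that $X$ is superreflexive if and only if $\theta_n(X)\to0$. Our embeddings are built from the trees in the following quantitative version of his theorem.

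\begin{theorem}\label{thm:trees}
Let $X$ be a Banach space.
\begin{enumerate}
\item[(i)] If $X$ is $2$-convex, then $\theta_n(X)\lesssim_X 1/\sqrt n$. Otherwise we have $\sqrt n\,\theta_n(X)\to\infty$.
\item[(ii)] If $X$ is infinite dimensional and superreflexive, then
$$\theta_n(X)=n^{-1/q(X)+o(1)}.$$
\end{enumerate}
\end{theorem}

When $X$ is not $p$-convex, Pisier's theorem~\cite{Pis75} supplies martingales whose increments are large on average. An embedding needs them to be large on every branch. To achieve this we run several martingales in complementary subspaces. Each starts where its expected remaining energy is largest, and the steps are coupled so that the total remaining energy hardly depends on the sign chosen. No sequence of signs can then exhaust any one of the martingales early.

Moving tangentially to a level set in order to neutralize a choice of sign is familiar from the games of Spencer~\cite{Spe77} and Kohn and Serfaty~\cite{KS06}. The special role of the exponent $2$ parallels the fact that Rademacher type $2$ can be tested on vectors of equal norm~\cite{Jam78}, which fails for other exponents~\cite{Tza79}. For earlier uses of dyadic trees to embed diamond and Laakso spaces, see~\cite{Ost14,Pis16}.

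\section{From dyadic trees to Laakso graphs}

\begin{lemma}\label{lem:embed}
Fix $m,n\in\N$ and $\e>0$. Suppose that the unit ball of each of the normed spaces $E_1,\ldots,E_{m+3}$ contains a dyadic tree of height $n$ whose increments all have norm in $[\e,4^m\e]$. Then $L_n$ embeds into $\R\oplus E_1\oplus\cdots\oplus E_{m+3}$ with distortion at most $14/\e$.
\end{lemma}

\begin{proof}
Let $h$ be the distance from the initial vertex of $L_n$. It increases by $1$ along each directed edge. For $1\le j\le n$, call the subgraph $Q$ that descends from an edge of $L_{n-j}$ a cell of size $|Q|=4^j$. In the notation of~\eqref{eq:rule}, it has endpoints $a,b$ and junctions $a',b'$, and it consists of six parts. The two parts meeting at $c_\pm$ form its side $\pm$. Define
$$
\tau_Q(u)\eqdef\pm\min\{h(u)-h(a'),\,h(b')-h(u)\}
$$
on the side $\pm$ of $Q$, and $\tau_Q(u)=0$ at all other vertices. On each part of $Q$, the function $\tau_Q$ is an affine function of $h$ with slope $-1$, $0$ or $1$. Also $|\tau_Q|\le|Q|/4$.

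Color the cells with $m+3$ colors, from the largest to the smallest. We require the color of a cell $R$ to differ from the colors of its $m$ nearest ancestors. If $R$ has an $m$th ancestor $R'$, we also require it to differ from the color of every cell that has an endpoint of $R'$ as a junction. Each vertex is a junction of at most one cell, so at most $m+2$ colors are excluded.

Let $x^i_\alpha$ and $d^i_\alpha$ denote the given tree in $E_i$ and its increments. For a cell $Q$ of color $i$, let $\alpha(Q)$ list the nonzero slopes on $Q$ of the functions $\tau_R$, where $R$ runs over the ancestors of $Q$ of color $i$ in decreasing order of size. Put
$$
f_i\eqdef\sum_{Q\text{ of color }i}\tau_Q\,d^i_{\alpha(Q)},\qquad F\eqdef(h,f_1,\ldots,f_{m+3}).
$$
The change of $f_i$ along a directed edge telescopes to $x^i_\alpha-x^i_\emptyset$ for some $\alpha$. Hence $F$ is $2$-Lipschitz.

Suppose first that $u\ne v$ and $h(u)=h(v)$. Let $Q$ be a smallest cell containing both, and let $i$ be its color. Then $u$ and $v$ lie on opposite sides of $Q$. Thus $\tau_Q(u)=-\tau_Q(v)$, and $r=|\tau_Q(u)|$ satisfies $\rho(u,v)\le2r$. Any other cell $R$ with $\tau_R(u)\ne\tau_R(v)$ is strictly contained in $Q$.

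Let $R\subsetneq Q$ have color $i$ and satisfy $\tau_R(u)\ne0$. By the coloring rule, its $m$th ancestor $R'$ is strictly contained in $Q$, and neither endpoint of $R'$ is a junction of $Q$. The cell $R'$ lies in a side of $Q$. At the endpoints of $R'$ and the junctions of $Q$, the values of $h$ are therefore four distinct multiples of $|R'|$. It follows that $r\ge|R'|=4^m|R|$. The cells $R$ in question have distinct sizes, so the sum of $|\tau_R(u)|$ over them is at most $4^{-m}r/3$. The same holds for $v$. Consequently,
\begin{equation}\label{eq:level}
\|f_i(u)-f_i(v)\|\ge2r\e-\frac23r\e\ge\frac\e2\rho(u,v).
\end{equation}

For general $u,v$, choose $v'$ on a directed path through $v$ with $h(v')=h(u)$. Write $\Delta=\|F(u)-F(v)\|$. Then $\rho(v,v')\le\Delta$, so $\|F(u)-F(v')\|\le3\Delta$. By~\eqref{eq:level} we get $\rho(u,v)\le(6/\e+1)\Delta$. Since necessarily $\e\le1$, the lemma follows.
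\end{proof}

Direct sums will be placed inside $X$ by Mazur's classical argument.

\begin{lemma}\label{lem:sum}
Let $X$ be infinite dimensional. Let $\mathcal P$ be a family of finite dimensional subspaces such that every closed subspace of finite codimension in $X$ contains a member of $\mathcal P$. For every $K\in\N$ there are $E_1,\ldots,E_K\in\mathcal P$ such that $\R\oplus E_1\oplus\cdots\oplus E_K$ is $4(K+1)$-isomorphic to a subspace of $X$.
\end{lemma}

\begin{proof}
Let $E_0$ be a line. Given $E_0,\ldots,E_{j-1}$, intersect the kernels of finitely many norming functionals to find a subspace $Y_j$ of finite codimension with $\|x\|\le2\|x+y\|$ for all $x\in E_0+\cdots+E_{j-1}$ and $y\in Y_j$. Choose $E_j\in\mathcal P$ inside $Y_1\cap\cdots\cap Y_j$. For $x_j\in E_j$ we then have
\begin{equation*}
\frac14\max_j\|x_j\|\le\|x_0+\cdots+x_K\|\le(K+1)\max_j\|x_j\|.\qedhere
\end{equation*}
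\end{proof}

\section{Proof of Theorems~\ref{thm:laakso}(i) and~\ref{thm:trees}(i)}

Pisier's renorming theorem~\cite{Pis75} states that a Banach space $Y$ is $p$-convex if and only if there is $C<\infty$ such that every $Y$-valued dyadic martingale $(M_k)_{k=0}^H$ with $M_0=0$ satisfies
\begin{equation}\label{eq:pisier}
\sum_{k=1}^H\E\|M_k-M_{k-1}\|^p\le C\,\E\|M_H\|^p.
\end{equation}
The left side is the $p$-energy of the corresponding tree,
$$
\En_p\eqdef\sum_{|\alpha|<H}2^{-|\alpha|}\|d_\alpha\|^p.
$$
A standard stopping time argument reduces matters to bounded trees.

\begin{lemma}\label{lem:bounded}
Fix $H\in\N$. If every dyadic tree of height $H$ in the unit ball of $Y$ has $\En_p\le B$, then~\eqref{eq:pisier} holds for this $H$ with $C\lesssim_pB$.
\end{lemma}

\begin{proof}
Put $W_k=\max_{j\le k}(\|M_{j-1}\|+\|M_j-M_{j-1}\|)$. This sequence is nondecreasing, and $W_k$ is determined by the first $k-1$ signs. For $i\in\mathbb Z$ let $I_i=\{k:\ 2^{i-1}<W_k\le2^i\}$. Condition on the signs that precede the first step in $I_i$, and stop the martingale at the end of $I_i$. After padding with zero increments, we obtain a dyadic tree of height $H$ in the ball of radius $2^i$. The left side of~\eqref{eq:pisier} is therefore at most
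$$
B\sum_{i\in\mathbb Z}2^{ip}\,\PP(W_H>2^{i-1})\lesssim_pB\,\E W_H^p.
$$
Since $W_H\le3\max_k\|M_k\|$, Doob's inequality completes the proof.
\end{proof}

\begin{corollary}\label{cor:energy}
A Banach space is $p$-convex if and only if the dyadic trees in its unit ball have uniformly bounded $p$-energy.
\end{corollary}

The next lemma is the main step.

\begin{lemma}\label{lem:two}
Fix $G>0$. Suppose that the unit balls of $E$ and $\widetilde E$ each contain a dyadic tree with $\En_2>G$. For all sufficiently large $n$, the unit ball of $E\oplus\widetilde E$ contains a dyadic tree of height $n$ whose increments all have norm in $[\e,2\e]$, where $\e=\frac14\sqrt{G/n}$.
\end{lemma}

\begin{proof}
After shrinking and perturbing the two trees slightly, we may assume that none of their increments vanishes. Let $H$ bound their heights, and put $\delta=\sqrt{G/(2n)}$. We take $n$ so large that $H\delta\le1$.

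Consider the tree in $E$. Let $V(\alpha)$ be the $2$-energy of the subtree rooted at $\alpha$. Write $l_\alpha=\|d_\alpha\|$ and $e_\alpha=d_\alpha/l_\alpha$. Then $V$ vanishes at the leaves, and elsewhere
$$
V(\alpha)=l_\alpha^2+\frac{V(\alpha,1)+V(\alpha,-1)}2.
$$
Hence the polynomial
$$
P_\alpha(t)\eqdef V(\alpha)+\frac{V(\alpha,1)-V(\alpha,-1)}{2l_\alpha}\,t-t^2
$$
satisfies $P_\alpha(0)=V(\alpha)$ and $P_\alpha(\pm l_\alpha)=V(\alpha,\pm1)$.

A state consists of a node $\alpha$ that is not a leaf and a coordinate $t\in(-l_\alpha,l_\alpha)$. Its value is $P_\alpha(t)$. Leaves are assigned the value $0$. Let $V^*$ be the maximum of $P_\alpha(t)$ over all such $\alpha$ and $|t|\le l_\alpha$. We have $V^*>G$. This maximum is attained at a state, because the value at $t=\pm l_\alpha$ is the value of a child at coordinate $0$.

We move a particle in $E$ while keeping track of a state. It starts in a state $(\alpha,t)$ of value $V^*$, at the position $x_\alpha+te_\alpha$. A move by $u\in[-\delta,\delta]$ adds $ue_\alpha$ to the position and $u$ to the coordinate. If the coordinate reaches or passes $\pm l_\alpha$, we transfer to the child $(\alpha,\pm1)$ with coordinate $0$, leaving the position unchanged.

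There are at most $H$ transfers. Each changes the difference between the position and $x_\alpha+te_\alpha$ by at most $\delta$. The latter point lies in the unit ball, so the position always has norm at most $1+H\delta\le2$. Each transfer changes the value by at most $C_0\delta$, where $C_0$ bounds $|P_\alpha'|$ on $[-l_\alpha-1,l_\alpha+1]$ for all $\alpha$. Call $V^*$ minus the current value the deficit of the particle. After each completed move the deficit is nonnegative, and at a leaf it exceeds $G$.

Make the same definitions in $\widetilde E$, enlarging $C_0$ if needed. When the two particles are in states $(\alpha,t)$ and $(\beta,\tilde t)$, choose $u,\tilde u\in\R$ with
$$
u^2+\tilde u^2=\delta^2\qquad\text{and}\qquad P_\alpha'(t)u+\widetilde P_\beta'(\tilde t)\tilde u=0.
$$
The two children of the current pair of positions are obtained by the moves $\pm(u,\tilde u)$. For both signs,
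$$
P_\alpha(t\pm u)+\widetilde P_\beta(\tilde t\pm\tilde u)=P_\alpha(t)+\widetilde P_\beta(\tilde t)-\delta^2.
$$
Along every branch, the sum of the two deficits during the first $n$ steps is therefore at most
$$
n\delta^2+2HC_0\delta=\frac G2+2HC_0\delta.
$$
For large $n$ this is less than $G$. Both deficits are nonnegative, so neither particle reaches a leaf, and the construction runs for $n$ steps on every branch.

The result is a dyadic tree in the ball of radius $2$ of $E\oplus\widetilde E$. Its increments have norm $\max\{|u|,|\tilde u|\}\in[\delta/\sqrt2,\delta]$. Dividing it by $2$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:laakso}(i) and~\ref{thm:trees}(i)]
Corollary~\ref{cor:energy} shows that
\begin{equation}\label{eq:theta upper}
X\text{ is $p$-convex}\implies\theta_n(X)\lesssim_{X,p}n^{-1/p}.
\end{equation}
Now suppose that $X$ is not $2$-convex, and fix $G>0$. No closed subspace of finite codimension is $2$-convex, so each of them has a tree with $\En_2>G$ in its unit ball. Apply Lemma~\ref{lem:sum} with $K=8$ to the spans of such trees. Group the eight subspaces into pairs and apply Lemma~\ref{lem:two} to each pair. Lemma~\ref{lem:embed} then applies with $m=1$. For all large $n$ we obtain
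$$
\theta_n(X)\gtrsim\sqrt{G/n}\qquad\text{and}\qquad c_X(L_n)\lesssim\sqrt{n/G}.
$$
The implied constants are universal and $G$ is arbitrary.
\end{proof}

\section{Proof of Theorems~\ref{thm:laakso}(ii) and~\ref{thm:trees}(ii)}

Subdividing a step, as in Lemma~\ref{lem:two}, preserves the $2$-energy but not the $p$-energy for $p>2$. We therefore balance whole steps, at the cost of using more subspaces.

\begin{lemma}\label{lem:many}
Fix an integer $H\ge2$ and $\pi,\e\in(0,1]$. There is an integer $K\lesssim(\log H)^2/\pi$ with the following property. Suppose that the unit ball of each of $E_1,\ldots,E_K$ contains a dyadic tree of height $H$ in which a random branch has, in expectation, at least $\pi H$ increments of norm at least $\e$. Then the unit ball of $E_1\oplus\cdots\oplus E_K$ contains a dyadic tree of height $\lfloor cH/\log H\rfloor$ whose increments all have norm at least $\e$. Here $c>0$ is universal.
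\end{lemma}

\begin{proof}
Call an increment large if its norm is at least $\e$. Take $K=K_1K_2$, where $K_1=\lceil2\log(2H)/\pi\rceil$ and $K_2\lesssim\log H$ satisfies $2^{K_2}>K_2H+1$.

We first combine a group of $K_1$ trees. Randomize each of them independently, as follows. At every node, swap the two subtrees with probability $1/2$. Choose $s$ uniformly from $\{-H,\ldots,H-1\}$. At time $t\in\{1,\ldots,H\}$, let the new tree perform step $t+s$ of the relabeled tree, with zero increment if $t+s\notin\{1,\ldots,H\}$. When $s>0$, it starts from the node $(1,\ldots,1)$ of depth $s$.

For every fixed sequence of signs and every $t$, the increment at time $t$ is large with probability at least $\pi/2$. Drive all $K_1$ trees by the same signs to obtain a tree in their direct sum. A fixed branch of it has an increment that is not large with probability at most $H(1-\pi/2)^{K_1}\le1/2$. So for some outcome of the randomization, at least half of the branches have only large increments. Doing this in every group gives $K_2$ such trees.

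In each of them, call a node alive if it is not a leaf and the increments at it and at all its ancestors are large. Let $V(\alpha)$ be the expected number of alive nodes on a random branch starting at $\alpha$. Then $V(\emptyset)\ge H/2$, and $V$ vanishes at the nodes that are not alive. At an alive node,
$$
V(\alpha,\pm1)=V(\alpha)-1\pm a_\alpha\qquad\text{with}\quad|a_\alpha|\le H.
$$
Place a particle in each tree at a node where $V$ is maximal. Its deficit is this maximum minus the current value of $V$.

Suppose that all the particles are at alive nodes, with corresponding numbers $a_1,\ldots,a_{K_2}$. The $2^{K_2}$ subset sums of these numbers lie in an interval of length $K_2H$, so two of them differ by at most $1$. This yields a nonzero $\sigma\in\{-1,0,1\}^{K_2}$ with $|\sum_i\sigma_ia_i|\le1$. For the sign $\pm$, move the $i$th particle to its child $\pm\sigma_i$ if $\sigma_i\ne0$, and leave it in place otherwise.

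This is a dyadic step in the direct sum with a large increment. For either sign, the total deficit grows by at most $K_2+1$. All deficits are nonnegative, so all the particles are at alive nodes while the total is less than $H/2$. We can thus perform $\lfloor H/(2K_2+2)\rfloor$ steps on every branch.
\end{proof}

In the next two lemmas, $q=q(X)\in(2,\infty)$ and $Y$ is a closed subspace of finite codimension in $X$. In particular $q(Y)=q$. We need estimates that do not depend on $Y$, and we obtain them by Pisier's submultiplicativity method~\cite{Pis75}. Let $\gamma_N(Y)$ be the least constant such that
$$
\sum_{k=1}^N\E\|M_k-M_{k-1}\|^2\le\gamma_N(Y)\,\E\|M_N-M_0\|^2
$$
for every $Y$-valued martingale on a finite probability space, dyadic or not.

\begin{lemma}\label{lem:gamma}
For every $N\in\N$ we have $\gamma_N(Y)\ge N^{1-2/q}$.
\end{lemma}

\begin{proof}
The sequence $\gamma_N=\gamma_N(Y)$ is nondecreasing, with $\gamma_1=1$. Grouping steps into blocks gives $\gamma_{NN'}\le\gamma_N\gamma_{N'}$. If the lemma failed, there would thus be $r\in[2,q)$ and $C<\infty$ with $\gamma_n\le Cn^{1-2/r}$ for all $n$.

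Take a dyadic tree in the unit ball of $Y$, and fix $\lambda\in(0,1]$. Let $\nu$ count the increments of norm at least $\lambda$ on a random branch. The norm of an increment is known before its sign is chosen, so the times just before and just after the $j$th such increment are stopping times. If there is no such increment, set both equal to the height. Sampling at these times for $j\le n$ gives
$$
\lambda^2n\,\PP(\nu\ge n)\le4\gamma_{2n}.
$$
Hence $\PP(\nu\ge n)\le1/2$ for some $n\lesssim_{C,r}\lambda^{-r}$ that does not depend on the tree. Applying this to subtrees gives $\PP(\nu\ge jn)\le2^{-j}$, and so $\E\nu\lesssim_{C,r}\lambda^{-r}$.

Summing over $\lambda=2^{-i}$ shows that $\En_{r'}$ is uniformly bounded for each $r'\in(r,q)$. By Corollary~\ref{cor:energy}, this contradicts $q(Y)=q$.
\end{proof}

We return to dyadic martingales by Maurey's empirical method~\cite{Pis81}.

\begin{lemma}\label{lem:dyadic}
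For every $N\ge2$ there is a positive integer $\ell\lesssim_X\log N$, independent of $Y$, such that the unit ball of $Y$ contains a dyadic tree of height $N\ell$ with $\En_2\gtrsim N^{1-2/q}/\ell$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:gamma}, there is a $Y$-valued martingale on a finite probability space with $M_0=0$, $\E\|M_N\|^2=1$ and
$$
\sum_{k=1}^N\E\|M_k-M_{k-1}\|^2\ge\frac12N^{1-2/q}.
$$
We use its natural filtration.

Label the nodes of the $2^\ell$-ary tree of depth $N$ by random atoms of this filtration. The root receives the whole space. The children of a node receive independent atoms of the next $\sigma$-algebra, sampled conditionally on the atom of their parent. Now follow a uniformly random branch. Let $\xi_k$ be the value of $M_k-M_{k-1}$ at its $k$th node, and let $\eta_k$ be the average of these values over that node and its siblings. With respect to both sources of randomness, $(\xi_k)$ has the law of the original difference sequence.

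Being superreflexive, $X$ has Rademacher type $s$ for some $s\in(1,2]$; see~\cite{Pis16}. Given the atom of the parent, $\eta_k$ is an average of $2^\ell$ independent vectors of mean zero. Symmetrization and the type inequality give
$$
\|\eta_k\|_{L_2}\lesssim_X2^{-\ell(1-1/s)}\|\xi_k\|_{L_2}.
$$
Choose $\ell\lesssim_X\log N$ so that this bound is at most $\|\xi_k\|_{L_2}/(2N)$. Since $\|\xi_k\|_{L_2}\le2$, we obtain
$$
\E\Big\|\sum_{k=1}^N(\xi_k-\eta_k)\Big\|^2\le4
\qquad\text{and}\qquad
\sum_{k=1}^N\E\|\xi_k-\eta_k\|^2\ge\frac18N^{1-2/q}.
$$
Fix a labeling for which the second quantity is positive and at least $N^{1-2/q}/32$ times the first.

For this labeling, $(\xi_k-\eta_k)$ is a martingale difference sequence in the branch. Revealing each child through $\ell$ successive signs produces a dyadic martingale of length $N\ell$ with the same final value. By Cauchy--Schwarz, its energy is smaller by a factor of at most $\ell$. Lemma~\ref{lem:bounded} now yields the required tree.
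\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:laakso}(ii) and~\ref{thm:trees}(ii)]
Write $q=q(X)$. In view of~\eqref{eq:known} and~\eqref{eq:theta upper}, which hold for all $p>q$, it remains to prove that
\begin{equation}\label{eq:goal}
\theta_n(X)\ge n^{-1/q-o(1)}\qquad\text{and}\qquad c_X(L_n)\le n^{1/q+o(1)}.
\end{equation}
The unit ball of $\ell_2^n$ contains a tree whose increments at depth $k-1$ all equal the $k$th coordinate vector divided by $\sqrt n$. For $q=2$, therefore, \eqref{eq:goal} follows from Lemma~\ref{lem:embed} and Dvoretzky's theorem.

Suppose that $q>2$ and $n$ is large. Apply Lemma~\ref{lem:dyadic} with $N=\lceil n(\log n)^2\rceil$, and put $H=N\ell$. There is $G=n^{1-2/q+o(1)}$ such that the unit ball of every closed subspace of finite codimension contains a tree of height $H$ with $\En_2\ge G$. Set
$$
\e\eqdef\sqrt{\frac G{2H}}=n^{-1/q+o(1)}.
$$
Let $\mu$ be the expected number of increments of norm at least $\e$ on a random branch of such a tree. The remaining increments contribute at most $G/2$ to $\En_2$. For each fixed $p>q$, H\"older's inequality and Corollary~\ref{cor:energy} give
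$$
\frac G2\le\mu^{1-2/p}\,\En_p^{2/p}\lesssim_{X,p}\mu^{1-2/p}.
$$
As $p$ may be arbitrarily close to $q$, we conclude that $\mu\ge\pi H$ for some $\pi=n^{-o(1)}$ that does not depend on the subspace.

Let $K=n^{o(1)}$ be given by Lemma~\ref{lem:many}, and put $m=\lceil\log_4(1/\e)\rceil$. Use Lemma~\ref{lem:sum} to select $(m+3)K$ subspaces spanned by trees as above. The direct sum of $\R$ and these subspaces embeds linearly into $X$ with distortion $n^{o(1)}$.

Split the subspaces into $m+3$ groups of size $K$. In each group, Lemma~\ref{lem:many} gives a tree of height $\lfloor cH/\log H\rfloor\ge n$, which we truncate to height $n$. Its increments have norm in $[\e,1]\subseteq[\e,4^m\e]$. Any one of these trees proves the first estimate in~\eqref{eq:goal}. Lemma~\ref{lem:embed}, applied to all of them, proves the second.
\end{proof}

\begin{thebibliography}{LNP09}

\bibitem[BG24]{BG24} F.~Baudier and C.~Gartland. Umbel convexity and the geometry of trees. \emph{Adv. Math.}, 438, 2024. arXiv:2103.16011.

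\bibitem[Bou86]{Bou86} J.~Bourgain. The metrical interpretation of superreflexivity in Banach spaces. \emph{Israel J. Math.}, 56:222--230, 1986.

\bibitem[Enf72]{Enf72} P.~Enflo. Banach spaces which can be given an equivalent uniformly convex norm. \emph{Israel J. Math.}, 13:281--288, 1972.

\bibitem[Jam72]{Jam72} R.~C. James. Some self-dual properties of normed linear spaces. In \emph{Symposium on Infinite-Dimensional Topology}, Ann. of Math. Studies 69, pages 159--175. Princeton Univ. Press, 1972.

\bibitem[Jam78]{Jam78} R.~C. James. Nonreflexive spaces of type 2. \emph{Israel J. Math.}, 30:1--13, 1978.

\bibitem[JS09]{JS09} W.~B. Johnson and G.~Schechtman. Diamond graphs and super-reflexivity. \emph{J. Topol. Anal.}, 1:177--189, 2009.

\bibitem[KS06]{KS06} R.~V. Kohn and S.~Serfaty. A deterministic-control-based approach to motion by curvature. \emph{Comm. Pure Appl. Math.}, 59:344--407, 2006.

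\bibitem[Kwa72]{Kwa72} S.~Kwapie\'n. Isomorphic characterizations of inner product spaces by orthogonal series with vector valued coefficients. \emph{Studia Math.}, 44:583--595, 1972.

\bibitem[Laa02]{Laa02} T.~J. Laakso. Plane with $A_\infty$-weighted metric not bilipschitz embeddable to $\R^n$. \emph{Bull. London Math. Soc.}, 34:667--676, 2002.

\bibitem[LNP09]{LNP09} J.~R. Lee, A.~Naor, and Y.~Peres. Trees and Markov convexity. \emph{Geom. Funct. Anal.}, 18:1609--1659, 2009.

\bibitem[LP01]{LP01} U.~Lang and C.~Plaut. Bilipschitz embeddings of metric spaces into space forms. \emph{Geom. Dedicata}, 87:285--307, 2001.

\bibitem[MN13]{MN13} M.~Mendel and A.~Naor. Markov convexity and local rigidity of distorted metrics. \emph{J. Eur. Math. Soc.}, 15:287--337, 2013.

\bibitem[Ost14]{Ost14} M.~I. Ostrovskii. On metric characterizations of the Radon--Nikod\'ym and related properties of Banach spaces. \emph{J. Topol. Anal.}, 6:441--464, 2014.

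\bibitem[Pis75]{Pis75} G.~Pisier. Martingales with values in uniformly convex spaces. \emph{Israel J. Math.}, 20:326--350, 1975.

\bibitem[Pis81]{Pis81} G.~Pisier. Remarques sur un r\'esultat non publi\'e de B.~Maurey. In \emph{S\'eminaire d'Analyse Fonctionnelle 1980--1981}, Exp.~V. \'Ecole Polytechnique, 1981.

\bibitem[Pis16]{Pis16} G.~Pisier. \emph{Martingales in Banach Spaces}. Cambridge Univ. Press, 2016.

\bibitem[Spe77]{Spe77} J.~Spencer. Balancing games. \emph{J. Combin. Theory Ser. B}, 23:68--74, 1977.

\bibitem[Tza79]{Tza79} L.~Tzafriri. On the type and cotype of Banach spaces. \emph{Israel J. Math.}, 32:32--38, 1979.

\end{thebibliography}

\end{document}
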